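\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\title[Centralizers of area-preserving diffeomorphisms]{Smale's centralizer problem for area-preserving surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Smale's twelfth problem asks whether every diffeomorphism of a closed manifold can be approximated by one that commutes only with its own iterates. We show that the answer is positive, in the $C^\infty$ topology, for every area-preserving diffeomorphism of a closed oriented surface. No hyperbolicity is assumed. The approximating maps are dissipative if an elliptic periodic point can be created by a small perturbation, and they are area-preserving otherwise. The second case is a consequence of a $C^\infty$ perturbation result: an elliptic point can always be created if the map has a non-trivial area-preserving symmetry which is infinitely tangent to the identity at some point.
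\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $(\Sigma,\omega)$ be a closed connected surface with an area form. We write $\Diff(\Sigma)$ for its group of $C^\infty$ diffeomorphisms, with the $C^\infty$ topology, and $\Diff(\Sigma,\omega)$ for the subgroup preserving $\omega$. The centralizer
\[
Z(f)=\{g\in\Diff(\Sigma) : fg=gf\}
\]
of a diffeomorphism $f$ contains the powers of $f$, and it is called \emph{trivial} if it contains nothing else. The twelfth problem on Smale's list \cite{Smale} asks whether every diffeomorphism of a closed manifold can be $C^r$-approximated, for all $r$, by one with trivial centralizer.

In this paper we answer this question when the map to be approximated is an area-preserving surface diffeomorphism.

\subsection{Centralizers and known results}

Trivial centralizers are known to be dense in the following situations:
\begin{enumerate}
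\item on the circle, in the $C^r$ topology for $r\geqslant 2$ (Kopell \cite{Kopell});
\item in the $C^\infty$ topology, among Axiom A diffeomorphisms with strong transversality (Palis and Yoccoz \cite{PY}) or without cycles (Fisher \cite{Fisher});
\item in certain classes of partially hyperbolic diffeomorphisms (Burslem \cite{Bur04});
\item on every closed manifold in the $C^1$ topology, and also among volume-preserving and among symplectic diffeomorphisms in that topology (Bonatti, Crovisier and Wilkinson \cite{BCW08,BCW09}).
\end{enumerate}
For area-preserving diffeomorphisms of the sphere, partial results in higher regularity were obtained by Burslem \cite{Bur05}.

An area-preserving map with an elliptic periodic point is not even partially hyperbolic, and the perturbations of \cite{BCW09} are only $C^1$-small. The main $C^\infty$ perturbation result available for area-preserving maps is the closing lemma \cite{AI,CGPZ,EH}, which comes from the Weyl law for Floer-theoretic spectral invariants. It does not control the periodic orbit that it creates.

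\subsection{Main results for area-preserving diffeomorphisms}

Our main result is the following.

\begin{theorem}\label{thm:main}
Every $f\in\Diff(\Sigma,\omega)$ is a $C^\infty$ limit of elements of $\Diff(\Sigma)$ with trivial centralizer.
\end{theorem}

Let $\E\subset\Diff(\Sigma,\omega)$ be the open set of maps having an elliptic periodic point. Theorem \ref{thm:main} is obtained by treating $\overline{\E}$ and its complement separately.

\begin{theorem}\label{thm:generic}
A $C^\infty$-generic $f\in\Diff(\Sigma,\omega)$ has an elliptic periodic point or a trivial centralizer.
\end{theorem}

\begin{theorem}\label{thm:elliptic}
Every $f\in\overline{\E}$ is a $C^\infty$ limit of elements of $\Diff(\Sigma)$ which commute with no $C^1$ diffeomorphism other than their powers.
\end{theorem}

The approximations in Theorem \ref{thm:elliptic} do not preserve area. Smale's question allows this, but one may also ask whether trivial centralizers are generic inside $\Diff(\Sigma,\omega)$. Theorem \ref{thm:generic} proves this outside $\E$, and we do not prove it on $\E$. We do show that the corresponding statement about commuting homeomorphisms is false there:

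\begin{theorem}\label{thm:top}
Every $f$ in an open and dense subset of $\E$ commutes with an area-preserving homeomorphism which is not a power of $f$.
\end{theorem}

In the $C^1$ topology, a generic area-preserving map without elliptic points is Anosov \cite{Newhouse}. To our knowledge this is open in the $C^\infty$ topology, so Theorem \ref{thm:generic} cannot be reduced to the hyperbolic case. What the classical arguments give is that a commuting diffeomorphism agrees with a power of $f$ to infinite order at a saddle. We say that $g$ is \emph{flat} at $x$ if it has the same Taylor series at $x$ as the identity. The step from one point to the whole surface is provided by the following perturbation result.

\begin{theorem}\label{thm:flat}
Let $f,g\in\Diff(\Sigma,\omega)$ commute. If $g\neq\Id$ and $g$ is flat at some point, then $f\in\overline{\E}$.
\end{theorem}

Near its flat points, $g$ is very close to the time-one map of a Hamiltonian, and this Hamiltonian is almost a first integral of $f$. We use it to find a small box in which the returns of $f$ are almost translations of an arc. An orbit can then be closed by a one-dimensional argument, at the moment when a saddle-node appears.

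\subsection*{Structure of the paper}

Section \ref{sec:prelim} lists the generic properties and the elementary estimates that we use. Theorem \ref{thm:elliptic} is proved in Section \ref{sec:dissipative}. In Section \ref{sec:proofs} we prove Theorems \ref{thm:generic}, \ref{thm:main} and \ref{thm:top}, the first two assuming Theorem \ref{thm:flat}. The proof of Theorem \ref{thm:flat} occupies Section \ref{sec:flat}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Periodic points and generic properties}

We use the following conventions:
\begin{itemize}
\item a Riemannian distance $d$ and a finite Darboux atlas are fixed on $\Sigma$;
\item the \emph{trace} of a periodic point $p$ of minimal period $n$ is that of $Df^n(p)$;
\item for $f\in\Diff(\Sigma,\omega)$, the point $p$ is \emph{elliptic} if its trace lies in $(-2,2)$, and \emph{hyperbolic} if it lies outside $[-2,2]$;
\item a property is \emph{generic} if it holds on a residual subset of $\Diff(\Sigma,\omega)$;
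\item $a\asymp b$ means that $a=O(b)$ and $b=O(a)$.
\end{itemize}

\begin{lemma}\label{lem:affine}
Let $r\geqslant1$, $0<\rho\leqslant1$, $y\in\R^2$, and let $L$ be an area-preserving affine map with $|L(y)-y|+\|DL-I\|\leqslant e$. If $e\rho^{-r-1}$ is small enough, there is an area-preserving diffeomorphism supported in $B(y,\rho)$, equal to $L$ on $B(y,\rho/4)$, and at $C^r$ distance $O(e\rho^{-r-1})$ from the identity.
\end{lemma}

\begin{proof}
The map $L$ is the time-one map of a Hamiltonian which is a polynomial of degree at most $2$ centered at $y$, with coefficients $O(e)$. Multiply it by a cut-off function supported in $B(y,\rho)$ and equal to $1$ on $B(y,\rho/2)$.
\end{proof}

In particular, the derivative along one periodic orbit can be perturbed freely, and a periodic point of trace $\pm2$ can be made elliptic. Hence all periodic points of a map outside $\overline{\E}$ are hyperbolic.

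\begin{prop}\label{prop:generic}
A generic $f\in\Diff(\Sigma,\omega)$ has the following properties:
\begin{enumerate}
\item distinct periodic orbits of the same period have distinct traces;
\item the periodic points are dense in $\Sigma$;
\item every hyperbolic periodic point has a transverse homoclinic point.
\end{enumerate}
\end{prop}

Property (1) follows from the generic non-degeneracy of periodic orbits \cite{Robinson} and Lemma \ref{lem:affine}. Property (2) is the generic density theorem of Cristofaro-Gardiner, Prasad and Zhang \cite{CGPZ} (see also \cite{AI,EH}). Property (3) is the main theorem of Le Calvez and Sambarino \cite{LCS}.

\subsection{Smooth functions and products of matrices}

The next lemma collects estimates obtained by comparing a function with its Taylor polynomials, in the manner of Yomdin \cite{Yomdin}.

\begin{lemma}\label{lem:smooth}
Let $\varphi$ be a smooth function defined near a compact set $D\subset\R^2$, and let $\nu,\epsilon>0$. The constants below depend only on $\varphi$, $D$, $\nu$, $\epsilon$ and $j$.
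\begin{enumerate}
\item If $\sigma=\delta^\epsilon$ is small and $y,z\in D$ are at distance at most $\sigma$, then
\[
\sup_{B(z,\sigma)}\sigma^j|D^j\varphi|=O\Big(\sup_{B(y,\sigma)}|\varphi|+\delta^3\Big).
\]
\item For $c\in\R$ and $0<s,t<1$, the subset of $D$ where $|\varphi-c|\leqslant s$ and $|d\varphi|\geqslant t$ has area $O(s\,t^{-1-\nu})$.
\item If $\varphi$ vanishes to infinite order at no point of $D$, there is $c>0$ such that the subset of $D$ where $|\varphi|\leqslant s$ has area $O(s^c)$.
\item For $0<t<1$, the set $\varphi(\{x\in D:|d\varphi(x)|\leqslant t\})$ can be covered by $O(t^{-\nu})$ intervals of length $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) After rescaling by $\sigma$, the function is $O(\delta^3)$-close in $C^j$ to its Taylor polynomial of degree $\lceil3/\epsilon\rceil+j$, and all norms on the polynomials of that degree are equivalent.

(2) At each point of the set, one of the two partial derivatives $\partial\varphi$ has absolute value at least $t/2$. On each line in the corresponding direction, approximate $\partial\varphi$ within $t/8$ by a piecewise polynomial of bounded degree with $O(t^{-\nu})$ pieces. This covers $\{|\partial\varphi|\geqslant t/2\}$ by $O(t^{-\nu})$ intervals on which $|\partial\varphi|\geqslant t/4$. Each of them meets $\{|\varphi-c|\leqslant s\}$ in a set of length at most $8s/t$.

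(3) Locally, some directional derivative of some order $k$ is bounded away from zero. If $k=0$ there is nothing to prove. Otherwise, van der Corput's sublevel estimate \cite{CCW} says that $\{|\varphi|\leqslant s\}$ meets each line in that direction in a set of length $O(s^{1/k})$.

(4) This is the quantitative Morse--Sard theorem of \cite{Yomdin}, which gives $O(t^{-2/k})$ intervals for a function of class $C^k$.
\end{proof}

\begin{lemma}\label{lem:matrix}
Let $T_1,\dots,T_n$ be matrices such that all products $T_j\cdots T_{i+1}T_i$ have norm at most $P$, where $P\geqslant1$. If $\|M_i-T_i\|\leqslant e$ for all $i$ and $neP\leqslant1$, then
\[
\|M_n\cdots M_1-T_n\cdots T_1\|\leqslant 2neP^2.
\]
\end{lemma}

\begin{proof}
Expanding the product bounds the left-hand side by $\sum_{k\geqslant1}\binom nk e^kP^{k+1}$, which is at most $P(\exp(neP)-1)$.
\end{proof}

\section{Construction of the dissipative approximations}\label{sec:dissipative}

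In this section we prove Theorem \ref{thm:elliptic}. The idea is to turn one elliptic orbit into a source, and to contract area everywhere else.

\begin{prop}\label{prop:source}
Every $f\in\E$ is a $C^\infty$ limit of diffeomorphisms with the following properties:
\begin{itemize}
\item there is exactly one hyperbolic repelling periodic orbit, its multipliers are not real, and its basin of repulsion $W$ is dense;
\item there are two hyperbolic sinks with different periods.
\end{itemize}
\end{prop}

\begin{proof}
Let $p$ be an elliptic point of period $m$. We first make some arbitrarily small area-preserving perturbations. By Lemma \ref{lem:affine} we may assume that the multipliers of $p$ are not roots of unity. By the Birkhoff normal form and Borel's lemma, there are then symplectic polar coordinates $(I,\theta)\in[0,\infty)\times\R/\Z$ near $p$, with $\omega=dI\wedge d\theta$, in which $f^m=R\circ k$. Here
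\[
R(I,\theta)=(I,\theta+a(I))
\]
and $k$ is flat at $p$. Cutting off the generating function of $k$ in smaller and smaller discs gives area-preserving maps $k'$, equal to $k$ near $p$, which tend to the identity in $C^\infty$. Replacing $f$ by $f\circ k'^{-1}$, we get $f^m=R$ near $p$.

After composing with the flow of a function of $I$ supported away from $I=0$, we may assume that $a$ is not constant. It then takes two rational values with different denominators. These give two periodic orbits of different periods and trace $2$, which we make elliptic by Lemma \ref{lem:affine}. We still have $f^m=R$ on a small disc around $p$ whose first $m$ iterates are disjoint and avoid these two orbits. We transport $(I,\theta)$ to these iterates by $f$, so that $I$ is $f$-invariant.

Fix a small $I_1>0$, and let $\Sigma_1=\Sigma\setminus\{I<I_1\}$ and $c=\Area(\Sigma)/m$. The integral of $(I-c)\,d\theta$ over $\partial\Sigma_1$ is $m(c-I_1)=\Area(\Sigma_1)$. As $\Sigma_1$ is connected, this form extends from a neighborhood of the boundary to a primitive $\lambda$ of $\omega$ on $\Sigma_1$. The vector field $Y$ defined by $\iota_Y\omega=-\lambda$ has divergence $-1$, and it equals $(c-I)\partial_I$ near $\partial\Sigma_1$. Extend it to $\Sigma$ as $y(I)\partial_I$, with $y(I)>0$ for $I>0$ and $y(I)=I$ near $0$.

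Let $f_\tau=\phi_Y^\tau\circ f$, where $\phi_Y$ is the flow of $Y$ and $\tau>0$ is small. The orbit of $p$ is a hyperbolic source of $f_\tau$ with non-real multipliers, and its basin $W$ contains $\{I\leqslant I_1\}$. On $\Sigma_1$ the Jacobian of $f_\tau$ is $e^{-\tau}$. The compact invariant set $\Sigma\setminus W\subset\Sigma_1$ therefore has zero area and contains no source. The two other elliptic orbits persist, with non-real multipliers and determinant less than $1$, so they become sinks.
\end{proof}

It remains to break the symmetries of the source. Here we follow the method of Kopell \cite{Kopell} and Palis--Yoccoz \cite{PY}.

\begin{proof}[Proof of Theorem \ref{thm:elliptic}]
It is enough to approximate a map $f$ having the properties listed in Proposition \ref{prop:source}. Let $p$ be a point of the source orbit, of period $m$. By Sternberg's theorem \cite{Sternberg}, the unstable manifold $W^u(p)$ can be smoothly identified with $\C$ in such a way that $f^m(z)=\zeta z$, with $|\zeta|>1$ and $\zeta\notin\R$. The non-periodic orbits in $W$ are thus parametrized by the torus $T=\C^*/\zeta^{\Z}$.

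Let $n_1\neq n_2$ be the periods of the two sinks. Let $K\subset T$ be the closure of the set of orbits attracted by a hyperbolic sink of period $n_1$. Since $W$ is dense, it meets the basins of both sinks. Hence $K$ is neither empty nor equal to $T$.

Let $g$ be a $C^1$ diffeomorphism commuting with $f$. It preserves the unique source orbit, so after composing it with a power of $f$ we may assume that $g(p)=p$. The derivative $Dg(p)$ commutes with $\zeta$, so it is the multiplication by some $\zeta'\in\C^*$. Then $g(z)=\lim_j\zeta^jg(\zeta^{-j}z)=\zeta'z$ on $W^u(p)$. Thus $g$ induces a translation of $T$ which preserves $K$. If this translation is trivial, then $g$ is a power of $f$ on $W$, and hence on $\Sigma$. So we only have to arrange that no non-trivial translation preserves $K$.

Let $\Delta\subset T$ be a small closed disc whose interior meets $\partial K$, and let $\mathcal H$ be the Baire space of diffeomorphisms of $T$ supported in $\Delta$. Lift $\Delta$ to a disc in $\C^*$; the iterates of this disc under $f$ are pairwise disjoint. Each $h\in\mathcal H$ lifts to a diffeomorphism $\tilde h$ of $\Sigma$ supported in it. The map $f\circ\tilde h$ agrees with $f$ near all periodic orbits and has the same basin $W$ and the same torus $T$, while $K$ is replaced by $h^{-1}(K)$.

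For a translation $v\neq0$, the set $\mathcal H_v$ of those $h$ for which $v$ preserves $h^{-1}(K)$ is closed. It also has empty interior. Indeed, given $h\in\mathcal H_v$, choose a boundary point $x$ of $h^{-1}(K)$ in the interior of $\Delta$, and a neighborhood $V\subset\Delta$ of $x$ disjoint from $V+v$. An arbitrarily small diffeomorphism supported in $V$ moves $x$ out of $h^{-1}(K)$. It changes this set in $V$ but not in $V+v$, and so destroys the invariance.

By Baire's theorem, there are $h$ arbitrarily close to the identity which lie in no $\mathcal H_v$ with $v\neq0$ of finite order. The translations preserving $h^{-1}(K)$ then form a closed torsion-free subgroup of $T$, which must be trivial.
\end{proof}

\section{Triviality and non-triviality of centralizers}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:generic}}

The boundary of the open set $\E$ is nowhere dense. It therefore suffices to show that $Z(f)$ is trivial when $f\notin\overline{\E}$ has the properties of Proposition \ref{prop:generic}. All periodic points of such an $f$ are hyperbolic. Let $g\in Z(f)$. Since $g$ preserves periods and traces, it maps each periodic orbit to itself.

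Let $p$ be a periodic point, of period $m$, and let $x$ be a transverse homoclinic point of $p$. The union of the orbits of $p$ and $x$ is a hyperbolic set, and by the shadowing lemma it is a Hausdorff limit of periodic orbits (see \cite{KH} for the standard facts of hyperbolic dynamics used here). So it is preserved by $g$, and $g(x)=f^k(x)$ for some $k$. Replacing $g$ by $f^{-k}g$, we assume that $g(x)=x$, and we must show that $g=\Id$.

The map $g$ fixes $p=\lim_jf^{mj}(x)$, so it preserves the curve $W^u(p)$. In a coordinate on this curve which linearizes $f^m$, the map $g$ commutes with an expansion and is therefore linear. It fixes $x\neq p$, so it is the identity on $W^u(p)$.

Choose coordinates at $p$ in which the local unstable manifold is the horizontal axis. By the inclination lemma, this axis is a $C^1$ limit of arcs of $W^u(p)$ disjoint from it. On each vertical line, $g-\Id$ thus has a sequence of distinct zeros converging to the axis. All its vertical derivatives therefore vanish along the axis, and $g$ is flat at $p$.

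Finally, write $g^*\omega=J\omega$. The smooth function $J$ is $f$-invariant, so $dJ$ vanishes at every hyperbolic periodic point. These points are dense, so $J$ is constant, equal to $J(p)=1$. Since $f\notin\overline{\E}$, Theorem \ref{thm:flat} gives $g=\Id$. \qed

\subsection{Proof of Theorem \ref{thm:main}}

If $f\in\overline{\E}$, apply Theorem \ref{thm:elliptic}. Otherwise, $f$ has a neighborhood in $\Diff(\Sigma,\omega)$ disjoint from $\E$, and trivial centralizers are dense in that neighborhood by Theorem \ref{thm:generic}. \qed

\subsection{Proof of Theorem \ref{thm:top}}

Consider the open and dense subset of $\E$ consisting of the maps with an elliptic point $p$ whose multipliers are not roots of unity of order at most $4$, and whose first Birkhoff coefficient is non-zero. Let $m$ be the period of $p$, and $F=f^m$. By the KAM theorem in the form of Lazutkin and P\"oschel \cite{Lazutkin,Poschel}, there is an arbitrarily small annulus around $p$, with smooth coordinates $(\theta,\rho)$, and a compact set $\mathcal C\subset\R$ of positive measure, such that
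\[
F(\theta,\rho)=(\theta+\rho,\rho)\qquad\text{for }\rho\in\mathcal C.
\]
For $\rho'<\rho''$ in $\mathcal C$, the annulus between the two corresponding circles is invariant. As $F$ is Lipschitz, on this annulus we have
\begin{equation}\label{eq:kam}
F^k(\theta,\rho)=(\theta+k\rho',\rho')+O\big((|k|+1)(\rho''-\rho')\big).
\end{equation}

Let $\mathcal C'$ be the set of irrational density points of $\mathcal C$. Call \emph{step map} a bijection obtained by cutting the annulus along finitely many circles with $\rho\in\mathcal C'$ and applying a power of $F$ on each piece. Step maps preserve area and commute with $F$. If the exponent changes from $a$ to $b\neq a$ at $\rho$, the \emph{jump} at $\rho$ is the number $\kappa\in(-\frac12,\frac12)\setminus\{0\}$ congruent to $(b-a)\rho$ modulo $1$.

We claim that a jump $\kappa$ can be replaced by two jumps of size less than any given $e\in(0,|\kappa|)$, located arbitrarily close to $\rho$, while changing the step map and its inverse by $O(|\kappa|)$. Let $A$ be the intersection of $\mathcal C'$ with a very short interval around $\rho$, and let $k$ tend to infinity with the sign of $\kappa$. The measure of $A\setminus(A-\kappa/k)$ tends to zero. By equidistribution, the set of $\rho'\in A$ for which $(k-a)\rho'$ is within $e/2$ of an integer has measure tending to $e|A|>0$. So for large $|k|$ there is such a $\rho'$ with $\rho'':=\rho'+\kappa/k\in A$. Use the exponent $a$ up to $\rho'$, the exponent $k$ between $\rho'$ and $\rho''$, and the exponent $b$ afterwards. Since
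\[
(k-b)\rho''=(k-a)\rho'+\big(\kappa-(b-a)\rho'\big)-b\kappa/k,
\]
both new jumps have size less than $e$. By \eqref{eq:kam}, wherever the old and new maps differ, both are $O(|\kappa|)$-close to the rotation by $a\rho$, and similarly for the inverses. This proves the claim.

Start with one cut, with exponent $0$ on the outer side and $1$ on the inner side. Apply the claim repeatedly to all jumps, so that they have size at most $2^{-j}$ at stage $j$. We do this within a subannulus which has circles of $\mathcal C'$ on both sides. The step maps and their inverses converge uniformly, and the limits are continuous because the jumps tend to zero. We obtain an area-preserving homeomorphism commuting with $F$. Extend it by $F$ on the inner disc, transport it by $f$ along the orbit of $p$, and extend it by the identity elsewhere. The result commutes with $f$. It equals $\Id$ on one irrational invariant circle and $F$ on another, so it is not a power of $f$. \qed

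\section{Flat symmetries and elliptic points}\label{sec:flat}

We now prove Theorem \ref{thm:flat}. Fix $f$ and $g$ as in its statement, and an integer $r\geqslant1$. We will produce elements of $\E$ arbitrarily $C^r$-close to $f$.

Let $Z$ be the set of points at which $g$ is flat. It is non-empty, compact and $f$-invariant. Since $\Sigma$ is connected and $g\neq\Id$, the map $g$ is not the identity on any neighborhood of $Z$.

\subsection{An approximate first integral}

\begin{lemma}\label{lem:alpha}
On a neighborhood of $Z$ there are a closed $1$-form $\alpha$ and a smooth function $E$ such that
\[
|\alpha(x)|\asymp d(x,g(x)),\qquad f^*\alpha-\alpha=dE,\qquad |E|+|dE|=O(|\alpha|^2).
\]
Moreover, if $\iota_X\omega=\alpha$ and $\xi=g-\Id$ in a Darboux chart, then
\begin{equation}\label{eq:X}
X=\xi+O\big(|\xi|^2+|\xi|\,|D\xi|\big).
\end{equation}
\end{lemma}

\begin{proof}
Near the diagonal of $\Sigma\times\Sigma$, the short geodesics give a homotopy between the two projections. The homotopy formula gives a primitive $\beta$ of $\mathrm{pr}_2^*\omega-\mathrm{pr}_1^*\omega$, and in a Darboux chart
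\[
\beta_{(x,y)}(a,b)=\omega\Big(y-x,\frac{a+b}2\Big)+O\big(|y-x|^2(|a|+|b|)\big).
\]
As $f$ preserves $\omega$, the form $(f\times f)^*\beta-\beta$ is closed and of size $O(d(x,y)^2)$. It has a primitive $e$ near the diagonal which vanishes on the diagonal.

Let $\alpha=(\Id,g)^*\beta$ and $E(x)=e(x,g(x))$. The form $\alpha$ is closed because $g$ preserves $\omega$, and $f^*\alpha-\alpha=dE$ because $f$ and $g$ commute. The expansion of $\beta$ gives \eqref{eq:X}. Since $\xi$ and $D\xi$ vanish on $Z$, it follows that $|\alpha|\asymp d(x,g(x))$ near $Z$, and the bound on $E$ and $dE$ follows.
\end{proof}

Cover $Z$ by finitely many small open balls $U_i$, and let $U$ be their union. Choose primitives $G_i$ of $\alpha$ on larger concentric balls $U_i'$, with radii such that $f(U_i)\subset U_j'$ whenever $f(U_i)$ meets $U_j$. In that case $G_j\circ f-G_i-E$ is constant on $U_i$. Let $\K=\{\kappa_1,\dots,\kappa_\ell\}$ be the set of these constants, and $\K_N$ the set of sums of at most $N$ elements of $\K$, with repetitions allowed. It has at most $(N+1)^\ell$ elements.

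\subsection{Choice of a scale and of a flow box}

Let $\gamma=10^{-3}$. For $\epsilon>0$ and $\delta>0$, we put
\[
\sigma=\delta^\epsilon,\qquad N=\lceil\sigma^{-r-4}\rceil .
\]
The proof uses finitely many inequalities of the form $\sigma^{-A}=o(\delta^{-a})$, in which $A,a>0$ depend only on $f$, $g$ and $r$. One of them is $N=o(\delta^{-\gamma})$. We fix $\epsilon$ so small that all of them hold, and then let $\delta$ tend to $0$. Implied constants may depend on $\epsilon$, but not on $\delta$.

The first lemma selects scales at which the multivaluedness of the primitive of $\alpha$ does no harm.

\begin{lemma}\label{lem:gap}
There are arbitrarily small $\delta$ for which every $\kappa\in\K_N$ with $|\kappa|\leqslant\delta$ satisfies $|\kappa|\leqslant\delta^2$.
\end{lemma}

\begin{proof}
Take a small $\delta_0$ and put $\delta_k=\delta_0^{10^k}$ for $0\leqslant k\leqslant\ell+1$. Let $N_0$ be the value of $N$ corresponding to $\delta_{\ell+1}$. As $\epsilon$ is small, $N_0^\ell\leqslant\delta_0^{-1}$. Let $V_k\subset\R^\ell$ be spanned by the integer vectors $m$ with $\max|m_i|\leqslant N_0$ and $|\sum m_i\kappa_i|\leqslant\delta_k$. These subspaces decrease, so $V_k=V_{k+1}$ for some $k\leqslant\ell$. By Cramer's rule, each generator $m$ of $V_k$ is a combination of at most $\ell$ generators of $V_{k+1}$, with coefficients $O(N_0^\ell)$. Hence $|\sum m_i\kappa_i|=O(\delta_0^{-1}\delta_k^{10})$, which is less than $\delta_k^2$. We take $\delta=\delta_k$.
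\end{proof}

From now on $\delta$ is as in Lemma \ref{lem:gap}. We write $Q_L=[-L,L]^2$.

\begin{lemma}\label{lem:box}
There is a chart $(u,v)\in Q_{25}$, contained in one of the balls $U_i$, such that:
\begin{enumerate}
\item $\omega$ is a constant multiple of $du\wedge dv$, and the changes of coordinates between $(u,v)$ and a Darboux chart dilated by $\sigma^{-1}$ have derivatives of each order bounded independently of $\delta$;
\item $X=h\,\partial_u$ for a constant $h\asymp\delta/\sigma$; in particular $|\alpha|\asymp\delta$, and $G_i$ is an affine function of $v$ whose slope has size $\asymp\sigma\delta$;
\item $g^m(u,v)=(u+mh,v)+O(h)$ and $Dg^m(u,v)=I+O(h)$, whenever $m\in\Z$ and both $(u,v)$ and $(u+mh,v)$ lie in $Q_{24}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M(\rho)$ be the maximum of $d(y,g(y))$ on the closed $\rho$-neighborhood of $Z$. This function is continuous, positive for $\rho>0$, and $O(\rho^k)$ for every $k$. So $M(\rho)=\delta$ for some small $\rho\geqslant\sigma$. Let $z$ be a point where the maximum is attained. The $\rho$-neighborhood of $Z$ contains a ball of radius $\sigma$ whose center is within $\sigma$ of $z$.

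By Lemma \ref{lem:smooth}(1), $\sigma^j|D^j\xi|=O(\delta)$ on $B(z,\sigma)$ for every $j$. By \eqref{eq:X} and the same lemma, $\sigma^j|D^j(X-\xi)|=O(\delta^2/\sigma)$ there. After dilating by $\sigma^{-1}$, the divergence-free vector field $(\sigma/\delta)X$ thus has bounded derivatives on a ball of definite size, and its length at the center is $\asymp1$. An area-preserving flow box of definite size, rescaled to $Q_{25}$, gives (1) and (2). In this chart, $g$ differs from $(u,v)\mapsto(u+h,v)$ by $O(h^2)$ in the $C^1$ norm. Composing $O(1/h)$ times gives (3).
\end{proof}

For $y\in U$, choose an index $i(y)$ with $y\in U_{i(y)}$, constant on $Q_{25}$, and write $G(y)=G_{i(y)}(y)$. If $y$ and $f(y)$ belong to $U$, then
\begin{equation}\label{eq:G}
G(f(y))-G(y)\in\K+O(|\alpha(y)|^2).
\end{equation}

\subsection{The return maps}

An orbit starting in $Q_1$ might leave $U$, or reach a region where the error in \eqref{eq:G} is too large. We first show that most orbits do not do so before time $N$.

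\begin{lemma}\label{lem:orbit}
There is $x\in Q_1$ whose iterates $x_n=f^n(x)$, $0\leqslant n\leqslant N$, satisfy:
\begin{enumerate}
\item $x_n\in U$ and $\delta^{1+\gamma}\leqslant|\alpha(x_n)|\leqslant\delta^{1-\gamma}$;
\item $G(x_n)-G(x)\in\K_N+O(\delta^{1.9})$;
\item $x_n\in Q_1$ for at least $20\sigma^{-r-1}$ values of $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z$ be the center of the chart, and consider the sets
\begin{align*}
B_1&=\{y\notin U: d(y,g(y))\leqslant\delta^{1/2}\},\\
B_2&=\{y\in U: |\alpha(y)|\geqslant\delta^{1-\gamma}\text{ and }|G(y)-G(z)-\kappa|\leqslant\delta\text{ for some }\kappa\in\K_N\}.
\end{align*}
The compact set $\Sigma\setminus U$ contains no flat point of $g$. By Lemma \ref{lem:smooth}(3), applied locally to a component of $g-\Id$, the area of $B_1$ is $O(\delta^c)$ for some $c>0$ independent of $\epsilon$. By Lemma \ref{lem:smooth}(2), the area of $B_2$ is $O(N^\ell\delta^{\gamma/2})$. Since $f$ preserves area, the points having an iterate in $B_1\cup B_2$ at a time between $0$ and $N$ form a set of area $o(\sigma^2)$. We discard them.

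Let $\mathcal V$ be the union of the sets $G_i(\{y\in U_i:|\alpha(y)|\leqslant\delta^{1+\gamma}\})$. By Lemma \ref{lem:smooth}(4), it is covered by $O(\delta^{-\gamma/2})$ intervals of length $\delta^{1+\gamma}$. We discard the points $x\in Q_1$ for which $G(x)$ is within $\delta^{1+\gamma}$ of $\mathcal V-\K_N$. By Lemma \ref{lem:box}(2), they have area $O(N^\ell\delta^{\gamma/2})=o(\sigma^2)$.

Finally, we discard the set $B_3$ of points of $Q_1$ which fail (3). Any orbit segment of $N+1$ points meets $B_3$ fewer than $20\sigma^{-r-1}$ times, as one sees by considering its first point in $B_3$. Integrating over $\Sigma$ gives $\Area(B_3)=O(\sigma^{-r-1}/N)=o(\sigma^2)$.

Since $\Area(Q_1)\asymp\sigma^2$, some $x\in Q_1$ remains. Suppose that $x_j\in U$ and $|\alpha(x_j)|\leqslant\delta^{1-\gamma}$ for all $j<n$. As $f$ and $g$ commute, $d(x_n,g(x_n))=O(\delta^{1-\gamma})$, so $x_n\in U$ because $x_n\notin B_1$. Summing \eqref{eq:G} gives (2) at time $n$. Since $G(x)-G(z)=O(\sigma\delta)$ and $x_n\notin B_2$, we get $|\alpha(x_n)|\leqslant\delta^{1-\gamma}$, and the induction continues. By (2), no $G(x_n)$ belongs to $\mathcal V$, which gives the lower bound in (1).
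\end{proof}

We translate the coordinates so that $x=(0,0)$. Lemma \ref{lem:box} remains valid on $Q_{20}$. Put
\[
\Lambda=\delta^{-5\gamma},\qquad \eta=\delta^{1/3},\qquad S=[-4,4]\times[-\eta,\eta].
\]
Let $R$ be the set of $n\in\{0,\dots,N\}$ with $x_n\in Q_{10}$, and for $n\in R$ let $t_n$ be the $u$-coordinate of $x_n$. The commutation with $g$ spreads the information on one orbit to the whole strip $S$.

\begin{prop}\label{prop:returns}
Let $y=(u,v)\in S$ and $0\leqslant n\leqslant N$.
\begin{enumerate}
\item If $f^n(y)\in Q_4$, then $n\in R$.
\item If $n\in R$, there is $b_n=O(\Lambda)$, independent of $y$, such that
\begin{align*}
f^{\pm n}(y)&=\big(u\pm t_n+O(\delta^{0.3}),\ v+O(\delta^{0.6})\big),\\
Df^{\pm n}(y)&=\mat1{\pm b_n}01+O(\delta^{0.3}).
\end{align*}
\end{enumerate}
\end{prop}

\begin{proof}
We begin with the orbit of $x$. At each $x_n$, let $X'$ be the vector orthogonal to $X$ with $\alpha(X')=1$. The frame $(X/\delta,\delta X')$ is symplectic, and its vectors have length $O(\delta^{-\gamma})$ by Lemma \ref{lem:orbit}(1). Since $f^*\alpha=\alpha+O(|\alpha|^2)$, the matrix of $Df(x_n)$ in these frames is
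\[
\mat1{O(\delta^{-2\gamma})}01+O(\delta^{1-3\gamma}).
\]
By Lemma \ref{lem:matrix}, each product of consecutive matrices is within $O(\delta^{0.9})$ of an upper unipotent matrix of norm $O(N\delta^{-2\gamma})$. Hence
\begin{equation}\label{eq:growth}
\|Df^{j-i}(x_i)\|=O(\Lambda)\qquad\text{for }0\leqslant i,j\leqslant N,
\end{equation}
where the case $j<i$ follows because the determinants are $1$.

Let $n\in R$. By Lemma \ref{lem:box}(2), $G(x_n)-G(x)=O(\sigma\delta)$. Lemmas \ref{lem:orbit}(2) and \ref{lem:gap} improve this to $O(\delta^{1.9})$. Since $X=h\,\partial_u$, we conclude that in the coordinates $(u,v)$,
\begin{equation}\label{eq:atx}
x_n=\big(t_n,O(\delta^{0.8})\big),\qquad Df^n(x)=\mat1{b_n}01+O(\delta^{0.9}),\qquad b_n=O(\Lambda).
\end{equation}

Next consider the ball of radius $2\eta$ around $x$ in these coordinates. We use fixed Darboux charts along the orbit, and argue by induction on $n\leqslant N$. If the earlier iterates of the ball stay within $O(\Lambda\eta)$ of the orbit of $x$, then \eqref{eq:growth} and Lemma \ref{lem:matrix} show that, on the ball, $Df^n$ differs from $Df^n(x)$ by $O(N\Lambda^3\eta)=O(\delta^{0.31})$. So the $n$-th iterate stays within $O(\Lambda\eta)$ of $x_n$ as well. For $n\in R$ the same bound on $Df^n$ holds in the coordinates $(u,v)$, by Lemma \ref{lem:box}(1). Together with \eqref{eq:atx}, this gives the formulas of (2) for $f^n$ on this ball. The same argument gives them for $f^{-n}$ on the ball of radius $2\eta$ around $x_n$.

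Now let $y\in S$. By Lemma \ref{lem:box}(3), we can write $y=g^m(y_0)$ with $mh=u+O(h)$ and $y_0=(O(h),v+O(h))$. Then
\[
f^n(y)=g^m(f^n(y_0)).
\]
If $f^n(y)\in Q_4$, then $f^n(y_0)\in Q_9$, and so $x_n\in Q_{10}$. This proves (1). If $n\in R$, the formulas at $y_0$ and Lemma \ref{lem:box}(3) give (2) for $f^n$, because $h=O(\delta^{0.9})$. For $f^{-n}$, choose instead $m$ with $mh=u-t_n+O(h)$, so that $y_0$ is within $2\eta$ of $x_n$.
\end{proof}

Let $i<j$ be elements of $R$ with $|t_i|,|t_j|\leqslant3$. Applying Proposition \ref{prop:returns} to $y=x_i$, we get
\begin{equation}\label{eq:add}
j-i\in R\qquad\text{and}\qquad t_{j-i}=t_j-t_i+O(\delta^{0.3}).
\end{equation}

\subsection{Closing an orbit}

We first choose the period. By Lemma \ref{lem:orbit}(3), at least $20\sigma^{-r-1}$ indices satisfy $|t_i|\leqslant2$. By the pigeonhole principle and \eqref{eq:add}, some $i\in R\setminus\{0\}$ has $|t_i|\leqslant\sigma^{r+1}/2$. Consider the minimum of $\sigma^{r+1}$ and of the numbers $|t_i|$ with $i\in R$ and $0<i\leqslant n$. As $n$ goes from $0$ to $N$, it decreases by at least $\sigma^{r+1}/2$. It therefore drops by at least $2\mu$ at some time $n$, where
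\[
\mu=\frac{\sigma^{r+1}}{4N}.
\]
We fix this $n\in R$ and put $t=|t_n|$. Then $t\leqslant\sigma^{r+1}$, and
\begin{equation}\label{eq:record}
|t_i|\geqslant t+2\mu\qquad\text{for all }i\in R\text{ with }0<i<n.
\end{equation}
Replacing $(u,v)$ by $(-u,-v)$ if necessary, we assume that $t_n=-t$. Let $R'=\{i\in R: i<n,\ |t_i|\leqslant3\}$. By \eqref{eq:add} and \eqref{eq:record}, the numbers $t_i$ with $i\in R'$ are $(t+\mu)$-separated, so
\begin{equation}\label{eq:count}
t\cdot\#R'=O(1).
\end{equation}

Let $\chi:\R\to[0,1]$ be a smooth function supported in $[-\frac14,\frac14]$ and equal to $1$ on $[-\frac18,\frac18]$, and let $a_s$ be the flow of $\chi(u)\partial_u$. The Hamiltonian $\chi(u)\chi(v)v$ generates, with respect to $du\wedge dv$, a flow $\psi_s$ such that
\[
\psi_s(u,v)=\big(a_s(u),\,v/a_s'(u)\big)
\]
for small $s$ and $v$. For $0\leqslant s\leqslant t$ we put $f_s=f\circ\psi_s$. By Lemma \ref{lem:box}(1), the $C^r$ distance from $f_s$ to $f$ is $O(t\sigma^{-r})=O(\sigma)$.

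The dynamics of $f_s$ on $S$ is described by a one-dimensional model. For $j\leqslant n$, let $A_j=A_{j,s}$ be the composition, in the order of increasing $i\in R'$ with $i<j$, of the maps
\[
u\longmapsto a_s(u+t_i)-t_i .
\]
We have $u\leqslant A_j(u)\leqslant A_n(u)$. By \eqref{eq:count}, every composition of consecutive factors has first derivative $\asymp1$ and second derivative $O(1)$. Let
\[
J_s=\{u\in[-1,1]: A_{n,s}(u)\leqslant u+t\}.
\]

\begin{lemma}\label{lem:model}
Let $y=(u,v)$, with $u$ within $\delta^{1/4}$ of $J_s$ and $|v|\leqslant\delta^{1/2}$, and let $0\leqslant j\leqslant n$. If $j\notin R$, then $f_s^j(y)\notin Q_4$. If $j\in R$, then
\[
f_s^j(y)=\big(A_j(u)+t_j+O(\delta^{0.29}),\ O(|v|+\delta^{0.59})\big).
\]
Moreover,
\[
Df_s^n(y)=\mat{A_n'(u)}{O(\delta^{-0.01})}0{1/A_n'(u)}+O(\delta^{1/4}).
\]
\end{lemma}

\begin{proof}
We have $f_s^j=f^j\circ\Psi_{j-1}\circ\dots\circ\Psi_0$, where $\Psi_i=f^{-i}\circ\psi_s\circ f^i$. Consider a point $(u',v')$ with $|u'|\leqslant2$ and $|v'|\leqslant\eta/4$. By Proposition \ref{prop:returns}, $\Psi_i$ is the identity near this point if $i\notin R'$. If $i\in R'$, then
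\[
\Psi_i(u',v')=\Big(a_s(u'+t_i)-t_i+O(\delta^{0.3}),\ \frac{v'}{a_s'(u'+t_i)}+O(\delta^{0.6})\Big).
\]
There are at most $N$ factors, and the model amplifies each error by a bounded factor. By induction on $j$,
\[
\Psi_{j-1}\circ\dots\circ\Psi_0(y)=\big(A_j(u)+O(\delta^{0.29}),\ O(|v|+\delta^{0.59})\big).
\]
This point stays in the required range because $u$ is close to $J_s$. One more application of Proposition \ref{prop:returns} gives the first two assertions.

For $i\in R'$, the derivative of $\Psi_i$ at the point reached at step $i$ is within $O(\Lambda^2\delta^{0.29})=O(\delta^{0.28})$ of
\[
\mat1{-b_i}01\mat{c_i}00{1/c_i}\mat1{b_i}01,\qquad c_i=a_s'(A_i(u)+t_i).
\]
These matrices are upper triangular, and their consecutive products have bounded diagonal entries and norm $O(N\Lambda)$. The product of all the $c_i$ is $A_n'(u)$. The last assertion follows from Lemma \ref{lem:matrix} and the formula for $Df^n$.
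\end{proof}

As for monotone families of circle diffeomorphisms, the first periodic point to appear in the model is almost neutral.

\begin{lemma}\label{lem:neutral}
There are $s\in[0,t]$ and $w\in J_s$ such that $A_n(w)=w+t+O(\delta^{0.29})$ and $A_n'(w)=1+O(\delta^{0.14})$.
\end{lemma}

\begin{proof}
Suppose first that $|t_i|>\frac12$ for all $i\in R$ with $0<i<n$. Near $0$, only the factor $i=0$ acts, so $A_{n,t}(u)=u+t$ there. We take $s=t$ and $w=0$.

Otherwise, $|t_i|\leqslant\frac12$ for some such $i$. By \eqref{eq:add}, $n-i\in R$ and $t_{n-i}=-t-t_i+O(\delta^{0.3})$. By \eqref{eq:record}, the numbers $t_i$ and $t_{n-i}$ have opposite signs, and their absolute values lie in $[t+2\mu,\frac23]$.

Let $s$ be the largest number in $[0,t]$ such that $J_s=[-1,1]$. Since $A_{n,t}(0)\geqslant t$, the non-negative function
\[
\Delta(u)=u+t-A_{n,s}(u),\qquad u\in[-1,1],
\]
vanishes at some point $w_0$. This point might be an endpoint, so we move it inwards along its orbit. Exchanging $i$ and $n-i$ if necessary, we may assume that $t_iw_0\leqslant0$. Put $w=A_i(w_0)+t_i$. Since $0\leqslant A_i(w_0)-w_0\leqslant t$, we have $|w|\leqslant1-2\mu$.

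Let $y_0=(w_0,0)$. By Lemma \ref{lem:model},
\[
f_s^n(y_0)=\big(w_0+O(\delta^{0.29}),O(\delta^{0.59})\big),\qquad f_s^i(y_0)=\big(w+O(\delta^{0.29}),O(\delta^{0.59})\big).
\]
The same lemma applies to these two points. Up to $O(\delta^{0.29})$, the first coordinate of $f_s^i(f_s^n(y_0))$ is $w$, and that of $f_s^n(f_s^i(y_0))$ is $A_n(w)-t$. The two points are equal, so $\Delta(w)=O(\delta^{0.29})$.

Now $\Delta\geqslant0$ at the points $w\pm\delta^{0.14}$, which lie in $[-1,1]$, and $\Delta''=O(1)$. Taylor's formula gives $\Delta'(w)=O(\delta^{0.14})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Take $s$ and $w$ from Lemma \ref{lem:neutral}, and let $y=(w,0)$. By Lemma \ref{lem:model},
\[
f_s^n(y)=y+O(\delta^{0.29}),\qquad M:=Df_s^n(y)=\mat1b01+O(\delta^{0.14}),
\]
where $b=O(\delta^{-0.01})$. Changing $b$ within the error term, we may assume that $b\neq0$.

If $0<j<n$ and $f_s^j(y)\in Q_4$, then $j\in R$, and the first coordinate of $f_s^j(y)$ differs from $w$ by $A_j(w)-w+t_j+O(\delta^{0.29})$. Since $0\leqslant A_j(w)-w\leqslant t$, it follows from \eqref{eq:record} that no intermediate iterate enters the ball $B(y,\mu)$.

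Let $e=\pm\delta^{0.1}$ have the sign of $b$. The matrix
\[
M'=\mat1b{-e}{1-be}
\]
has determinant $1$ and trace $2-be\in(-2,2)$, and $M'M^{-1}=I+O(\delta^{0.08})$. Let $L$ be the affine map with linear part $M'M^{-1}$ which sends $f_s^n(y)$ to $y$. Lemma \ref{lem:affine} gives an area-preserving diffeomorphism $\varphi$, supported in $B(y,\mu/2)$ and equal to $L$ near $f_s^n(y)$. On $\Sigma$, its $C^r$ distance from the identity is $O(\delta^{0.08}\mu^{-r-1}\sigma^{-r})$, which tends to $0$ with $\delta$.

The point $y$ has period $n$ for $\varphi\circ f_s$, and the derivative of the $n$-th iterate at $y$ is $M'$. Hence $\varphi\circ f_s\in\E$. These maps converge to $f$ in the $C^r$ topology as $\delta\to0$. Since $r$ was arbitrary, $f\in\overline{\E}$.
\end{proof}

\end{document}
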